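# All short-range solutions of the lognormal ⋆-equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all stationary short-range random measures on ℝ^d that are lognormal ⋆-scale invariant, with no moment assumption. Each is a subcritical or critical Gaussian multiplicative chaos, or a stable atomic measure directed by one. This proves a conjecture of Duplantier, Rhodes, Sheffield and Vargas. We also construct the critical solution, and prove its uniqueness, for covariance seeds that are merely continuous.

## 1. Introduction

A random Radon measure $M$ on $\mathbb R^d$ satisfies the *lognormal ⋆-equation* if, for every $t>0$,

$$M(dx)\overset{\rm law}{=}e^{\omega_t(x)}\,\widetilde M(e^t dx).\tag{⋆}$$

Here $\omega_t$ is a stationary, stochastically continuous Gaussian field, taken in a measurable version. The measure $\widetilde M$ is a copy of $M$ independent of $\omega_t$, and $\widetilde M(e^tdx)$ denotes $A\mapsto\widetilde M(e^tA)$. No relation between the fields $\omega_t$ for different $t$ is assumed.

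We say that $M$ has *range* $R$ if its restrictions to any two sets at distance at least $R$ are independent. A **solution** is a stationary random measure of finite range that satisfies (⋆) and is not almost surely zero.

A *seed* is a continuous, compactly supported covariance function $k$ with $k(0)=1$. It defines a centred Gaussian field $X$ by

$$\mathbb E[X_t(x)X_s(y)]=\int_0^{t\wedge s}k(e^u(x-y))\,du .$$

### Previous results

Allez, Rhodes and Vargas [1] proved that a stationary measure satisfying (⋆) and having a moment of order $1+\delta$ is a subcritical Gaussian multiplicative chaos [10], up to an independent factor. In place of finite range, they assume regularity and decay of the covariance of $\omega_t$. Rhodes, Sohier and Vargas [16] extended this to infinitely divisible $\omega_t$ under the same moment assumption, and left the case without moments open.

Solutions with infinite mean were constructed by Barral, Jin, Rhodes and Vargas [2] and by Duplantier, Rhodes, Sheffield and Vargas [7]. Section 4.1 of [7] conjectures that there is always an $\alpha\in(0,1]$ with $\mathbb Ee^{\alpha\omega_t(0)}=e^{-dt}$, and that the short-range solutions form four explicit families. This is the continuum counterpart of the Durrett–Liggett theorem [8]. Stationarity is explicit in [1, 16] and implicit in [7]; it cannot be dropped (Section 6).

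Later uniqueness theorems start from a given Gaussian field. They characterize its chaos assuming finite expectation [17], or show that different approximations give the same critical [9] or supercritical [3] limit. They do not classify the solutions of (⋆). To my knowledge, the existence of $\alpha$ and uniqueness in the three families with infinite mean have remained open.

### Result

**Theorem.** Let $d\ge1$.

**(a)** Equation (⋆) has a solution if and only if there are $\alpha\in(0,1]$, $\gamma\in[0,\sqrt{2d}]$ and a seed $k$ such that

$$\alpha\,\omega_t\overset{\rm law}{=}\gamma X_t-(d+\gamma^2/2)\,t\qquad\text{for all }t>0.\tag{1}$$

**(b)** If $\alpha=1$, the solution is unique in law up to a positive constant factor. Call it $N_{k,\gamma}$.

- For $\gamma^2<2d$, it is the chaos $\lim_t e^{\gamma X_t(x)-\gamma^2t/2}dx$.
- For $\gamma^2=2d$, it is the limit in law of $N_{k,\gamma'}$ as $\gamma'\uparrow\gamma$, under the normalization $\mathbb E e^{-N_{k,\gamma'}([0,1)^d)}=1/2$. If $k$ is $C^1$, as in [7], it is a multiple of the derivative martingale limit $\lim_t(\gamma t-X_t(x))e^{\gamma X_t(x)-dt}dx$.

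**(c)** If $\alpha<1$, the solutions are exactly the random measures for which there is $c>0$ with

$$\mathbb E\,e^{-M(f)}=\mathbb E\exp\Big(-c\int f^\alpha\,dN_{k,\gamma}\Big)\qquad\text{for all Borel }f\ge0 .$$

The choices $\alpha=1$ or $\alpha<1$, and $\gamma^2<2d$ or $\gamma^2=2d$, give the four conjectured families.

### Method

We use the strategy of Kolesko and Mentemeier [12] for the critical multivariate smoothing transform, which builds on [4, 8, 13]. Ratios of values of one minus the Laplace transform have superharmonic limits (Section 2). An unknown fixed point is then disintegrated over the random weights (Section 3).

On a tree, one finishes with a product formula along stopping lines. That formula is unavailable here. We replace it by three arguments:

- a Cameron–Martin shift at vanishing scales, which determines the atoms;
- an inequality that bounds the mass of a diffuse measure by pairs of separated cubes;
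- a uniqueness lemma for Gaussian walks below an arbitrary barrier.

Recovering the covariance from small balls goes back to [1, 16], truncation by a barrier is used in [5, 7], and Cameron–Martin shifts rooted at a point of the measure are central in [17].

### Notation and tools

We write $Q=[0,1)^d$ and $M(f)=\int f\,dM$. Balls $B(x,r)$ are open. The cubes of *generation* $n$ are $e^{-n}(z+Q)$, $z\in\mathbb Z^d$. Constants $C$ may change from line to line. Besides standard Gaussian facts, we use two classical theorems.

**Kingman's theorem** ([11]; [6, Theorem 10.1.III]). A random measure is *completely random* if it takes independent values on disjoint sets. Such a measure has the form

$$\mu_0+\sum_j m_j\delta_{x_j}+\int m\,\delta_x\,\Xi(dx,dm).$$

Here $\mu_0$ is deterministic and diffuse, the $x_j$ are deterministic, and the $m_j\ge0$ are independent. The process $\Xi$ is an independent Poisson process whose intensity charges no set $\{x\}\times(0,\infty)$.

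By inner regularity, independence on disjoint compact sets is enough. Local finiteness implies that $m\wedge1$ is integrable, locally in $x$, against the intensity of all the atoms $(x,m)$.

**Preston's inequality** [15]. If probability densities on $\mathbb R^n$ satisfy $p'(y\vee y')\,p(y\wedge y')\ge p(y)\,p'(y')$ for all $y,y'$, then $p'$ stochastically dominates $p$.

## 2. The exponent α

Let $M$ be a solution of range $R$.

Almost surely, $M$ charges every ball. Indeed, (⋆) shows that $\mathbb P(M(B(0,r))=0)$ does not depend on $r$. It therefore equals $p:=\mathbb P(M=0)<1$. Two distant balls give $p\le p^2$, so $p=0$.

**Lemma 1.** Let $\ell\ge1$, $t=\log(2(\ell+R)/\ell)$ and $F(\lambda)=\mathbb E[1-e^{-\lambda M(\ell Q)}]$. Then

$$F(\lambda)\ge\mathbb E\Big[1-\big(1-F(\lambda e^{\omega_t(0)})\big)^{2^d}\Big].\tag{2}$$

If $\theta>0$ and $2^d\,\mathbb Ee^{q\omega_t(0)}>1$ for all $q\in[0,\theta]$, then $F(\lambda)\le C\lambda^\theta$.

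*Proof.* Put $\nu=\widetilde M(e^t\cdot)$. The integral $\int_{\ell Q}e^{\omega_t}d\nu$ is an average of the numbers $e^{\omega_t(x)}\nu(\ell Q)$. Concavity and stationarity give

$$F(\lambda)\ge\mathbb E\big[1-\exp\big(-\lambda e^{\omega_t(0)}\widetilde M(e^t\ell Q)\big)\big].$$

The cube $e^t\ell Q$ contains $2^d$ translates of $\ell Q$ at mutual distances at least $R$. This proves (2).

Let $h(x)=F(e^{-x})$. It decreases to $0$, and $\log h$ is 1-Lipschitz because $F$ is concave. Suppose that $r(x)=e^{\theta x}h(x)$ is unbounded.

Then for each $n$ there is $x_n\ge n$ with $r\ge r(x_n)/2$ on $[x_n,x_n+n]$. Otherwise we could start at $n$ and halve $r$ repeatedly by steps to the right of length at most $n$. These points would tend to infinity, since $r$ is continuous and positive. As $r(x+y)\le e^{\theta y}r(x)$ for $y\ge0$, the function $r$ would be bounded.

Along a subsequence, $h(x_n+\cdot)/h(x_n)$ converges locally uniformly to a function $H$ with $H(0)=1$ and $H(y)\ge\frac12\min(1,e^{-\theta y})$. By (2) and Fatou's lemma,

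$$H(y)\ge2^d\,\mathbb EH(y-\omega_t(0)).$$

Let $G_j$ be a sum of $j$ independent copies of $\omega_t(0)$. Iterating gives

$$2\ge2^{dj}\,\mathbb E\min(1,e^{\theta G_j}).\tag{3}$$

Let $q$ minimize $\varphi(q)=\log\mathbb Ee^{q\omega_t(0)}$ on $[0,\theta]$. Under the law $\mathbb P^q$ tilted by $e^{qG_j}$, the variable $G_j$ has mean $j\varphi'(q)$ and variance $O(j)$. We have $\varphi'(q)\le0$ if $q>0$, and $\varphi'(q)\ge0$ if $q<\theta$. Hence, by Jensen's inequality,

$$\mathbb E\min(1,e^{\theta G_j})=e^{j\varphi(q)}\,\mathbb E^q e^{-qG_j^+-(\theta-q)G_j^-}\ge e^{j\varphi(q)-O(\sqrt j)}.$$

This contradicts (3). ∎

The hypothesis of Lemma 1 holds for small $\theta$. So $M(Q)$ has a moment of some positive order.

**Lemma 2.** There are $\sigma,b\ge0$ and a seed $k$, vanishing outside $B(0,R)$, such that $\omega_t\overset{\rm law}{=}\sigma X_t-bt$ for all $t$.

*Proof.* Let $a_t$ and $K_t$ be the mean and covariance function of $\omega_t$. For small $q\in(0,\frac12]$, set

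$$T_q(x,\delta)=\mathbb E\big[M(B(0,\delta))^qM(B(x,\delta))^q\big]\in(0,\infty).$$

The map $y\mapsto e^{\omega_t(y)}$ is continuous in $L^1$. Hence $(\int e^{\omega_t}d\pi)^q\to e^{q\omega_t(x)}$ in $L^2$ as $\delta\to0$, uniformly over probability measures $\pi$ on $B(x,\delta)$. Conditioning on $\widetilde M$ in (⋆) gives

$$\lim_{\delta\to0}\log\frac{T_q(x,\delta)}{T_q(e^tx,e^t\delta)}=2qa_t+q^2\big(K_t(0)+K_t(x)\big).\tag{4}$$

The left side telescopes in $t$. Comparing coefficients of $q$ and $q^2$, we get

$$a_{t+s}=a_t+a_s,\qquad K_{t+s}(x)=K_t(x)+K_s(e^tx).$$

At $x=0$ the left side of (4) is nonpositive, so $a_t\le0$. Additive functions of constant sign are linear. Thus $a_t=-bt$ and $K_t(0)=\sigma^2t$.

For $|x|>R$ and small $\delta$ we have $T_q(x,\delta)=T_{q/2}(0,\delta)^2$. Then (4) gives $K_t(x)=0$.

If $\sigma=0$, we are done. Otherwise let $\kappa_n$ be the spectral probability measure of $k_n=nK_{1/n}/\sigma^2$. We have

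$$K_t(x)=\frac{\sigma^2}n\sum_{0\le i<\lfloor nt\rfloor}k_n(e^{i/n}x)+O(1/n),$$

with no error term when $t=1$. So the spectral measure of $K_1/\sigma^2$ is an average of dilations of $\kappa_n$ by factors at least $1$. Therefore $(\kappa_n)$ is tight. A subsequence of $(k_n)$ converges locally uniformly to a seed $k$, and $K_t(x)=\sigma^2\int_0^tk(e^sx)\,ds$. ∎

Define

$$\psi(\theta)=d-b\theta+\sigma^2\theta^2/2,\qquad\text{so that}\qquad\mathbb Ee^{\theta\omega_t(0)}=e^{(\psi(\theta)-d)t}.$$

**Proposition 3.** The function $\psi$ has a smallest positive zero $\alpha$, and $\alpha\le1$. Equation (1) holds with $\gamma=\alpha\sigma\le\sqrt{2d}$. For $0<\theta<\alpha$ we have $\mathbb EM(Q)^\theta<\infty$, and

$$\mathbb E[M(g)\wedge1]\le C_\theta\Big(\int g\,dx\Big)^\theta\tag{5}$$

for every Borel $g\ge0$ vanishing outside a translate of $Q$.

*Proof.* In Lemma 1, $2^d\,\mathbb Ee^{q\omega_t(0)}=(1+R/\ell)^{-d}e^{t\psi(q)}$. If $\psi>0$ on $[0,\theta]$, we may take $\ell$ large and obtain

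$$\mathbb E[\lambda M(Q)\wedge1]\le C\lambda^\theta.\tag{6}$$

This is impossible for $\theta>1$, because the left side is concave and positive for $\lambda>0$. So $\psi$ vanishes somewhere in $(0,1]$.

The identity $\psi(\alpha)=0$ gives (1). Also $0\ge\alpha\psi'(\alpha)=\gamma^2/2-d$. The bound (6) holds for every $\theta<\alpha$, which gives the moments.

For (5), assume that $g$ vanishes outside $Q$, and let $\lambda>\int g$. The measure

$$M^\flat(dx)=\mathbf 1\{M(B(x,\sqrt d))\le1/\lambda\}\,M(dx)$$

is stationary and satisfies $M^\flat(Q)\le M(Q)\wedge\lambda^{-1}$. Hence $\mathbb EM^\flat(g)\le C\lambda^\theta$ by (6). It equals $M$ on $Q$ unless $M(B(0,2\sqrt d))>1/\lambda$, and this event has probability at most $C\lambda^\theta$. Let $\lambda\downarrow\int g$. ∎

Conversely, under (1) we have $\psi(\theta)=(\theta/\alpha-1)\big(\gamma^2\theta/(2\alpha)-d\big)$. So the $\alpha$ in (1) is always the smallest positive zero of $\psi$.

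**The case $\sigma=0$.** By (⋆), $M$ has range $Re^{-t}$ for every $t$, so it is completely random. Kingman's theorem and stationarity give $\mathbb Ee^{-M(f)}=\exp(-\int z(f(x))\,dx)$ for some function $z$. Equation (⋆) reads $z(\lambda)=e^{dt}z(e^{-dt/\alpha}\lambda)$, so $z(\lambda)=c\lambda^\alpha$. This is the classification in (b) and (c), with $N_{k,0}$ equal to Lebesgue measure.

In Sections 3 and 4 we assume $\sigma>0$.

## 3. Disintegration and reduction to α = 1

### The coupling

Let $\kappa$ be the spectral measure of $k$. The spectral measure $\varpi$ of $X_1$ is the average over $s\in[0,1]$ of the dilations of $\kappa$ by $e^s$. Since $k$ has compact support, $\kappa$ has an analytic density. In particular, $\varpi$ charges the unit ball.

Take independent centred stationary Gaussian fields $\zeta_i^j$, $i,j\ge0$. The spectral measure of $\zeta_i^j$ is the restriction of $\varpi$ to $\{|\xi|\le1\}$ if $j=0$, and to $\{e^{j-1}<|\xi|\le e^j\}$ if $j\ge1$. These fields are smooth. Set

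$$X_n(x)=\sum_{i<n}\sum_{j\ge0}\zeta_i^j(e^ix),\qquad Y_n(x)=\sum_{i+j<n}\zeta_i^j(e^ix),\qquad\omega_n=\sigma X_n-bn,$$

$$\mathcal F_n=\sigma(\zeta_i^j:i<n),\qquad\mathcal G_n=\sigma(\zeta_i^j:i+j<n).$$

Each series in $j$ converges almost surely at each fixed point. By Fubini's theorem, it converges almost everywhere for any measure independent of its terms. We give it the value $0$ elsewhere.

The field $Y_n$ is a smooth substitute for $X_n$, which need not be continuous. We have $\mathcal G_n\subset\mathcal F_n$ and $\mathcal G_\infty=\mathcal F_\infty$. The increments $Y_n-Y_{n-1}$ are independent and have spectrum in $\{|\xi|\le e^{n-1}\}$. Their variances $v_n=\varpi(|\xi|\le e^{n-1})$ are positive and increase to $1$. With $V_n=v_1+\dots+v_n$,

$$\operatorname{Var}(X_n(x)-Y_n(x))=n-V_n=o(n).$$

For each $m$, take a copy $M_m$ of $M$ independent of $\mathcal F_m$. For $n<m$, define

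$$M_n(dx)=\exp\Big(\sigma\sum_j\zeta_n^j(x)-b\Big)M_{n+1}(e\,dx).$$

By (⋆), these joint laws are consistent as $m$ varies. Kolmogorov's theorem puts all the $M_n$ and $\zeta_i^j$ on one space. With $M=M_0$ and $M^{(n)}=M_n(e^n\cdot)$, we have

$$M=e^{\omega_n}M^{(n)}.\tag{7}$$

Each $M_n$ has the law of $M$, and $(M_n,(\zeta_i^j)_{i\ge n,\,j\ge0})$ is independent of $\mathcal F_n$. The measures $M^{(n)}$ and the fields $\zeta_i^j(e^i\cdot)$ are jointly stationary.

By (7), $M$ has range $Re^{-n}$ conditionally on $\mathcal F_n$. Let $n\to\infty$ in $\mathbb E[e^{-M(f)-M(g)}\mid\mathcal F_n]$, for a countable dense family of pairs $f,g\in C_c^+$ with disjoint supports. We find that **$M$ is completely random conditionally on $\mathcal F_\infty$.**

By Kingman's theorem, the diffuse part $M_c$ of $M$ is $\mathcal F_\infty$-measurable. Let $\Lambda(dx,dm)$ be the conditional intensity of the point process of atoms $(x,M\{x\})$. Almost surely,

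$$\int_{D\times(0,\infty)}(m\wedge1)\,d\Lambda<\infty\qquad\text{for all bounded }D.\tag{8}$$

### Thick points

**Lemma 4.** Almost surely, $X_n(x)/n\to\gamma$ and $Y_n(x)/n\to\gamma$ for $M$-almost every $x$.

*Proof.* Let $Z_n$ be $X_n$ or $Y_n$. Fix $u\in\mathbb R$ and $\theta\in(0,\alpha)$, and put $U=\sigma X_n+uZ_n$. For a cube $I$ of generation $n$ and a point $x_I\in I$,

$$\operatorname{Var}U(x_I)=(\sigma+u)^2n+o(n),\qquad\sup_{x\in I}\operatorname{Var}(U(x)-U(x_I))=o(n).$$

This follows from $n-V_n=o(n)$ and the continuity of $k$ at $0$.

Tilting by $e^{\theta U(x_I)}$ therefore shifts $U-U(x_I)$ by $o(n)$, uniformly on $I$. Jensen's inequality under the tilted law gives, for every deterministic measure $\nu$,

$$\mathbb E\Big(\int_Ie^Ud\nu\Big)^\theta\le\nu(I)^\theta\,e^{\theta^2(\sigma+u)^2n/2+o(n)}.$$

Apply this conditionally with $\nu=M^{(n)}$. Sum over the $O(e^{dn})$ cubes meeting $Q$, using the subadditivity of $y\mapsto y^\theta$:

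$$\mathbb E\Big(\int_Qe^{u(Z_n-\gamma n)}dM\Big)^\theta\le\exp\Big(n\big[d-\theta b+\tfrac12\theta^2(\sigma+u)^2-\theta u\gamma\big]+o(n)\Big).$$

As $\theta\uparrow\alpha$, the bracket tends to $\alpha^2u^2/2$. Take $u=\pm\delta$, and note that $\alpha^2\delta^2/2<\alpha\delta^2$. For $\theta$ close to $\alpha$, it follows that

$$\mathbb E\big[M(Q\cap\{|Z_n-\gamma n|>\delta n\})^\theta\big]$$

decays exponentially. These masses are thus almost surely summable. The Borel–Cantelli lemma for the measure $M$, and stationarity, finish the proof. ∎

### The atoms

**Proposition 5.** If $\alpha=1$, then $M$ is diffuse and $\mathcal F_\infty$-measurable. If $\alpha<1$, there is a random Radon measure $N$ such that

$$\mathbb E[e^{-M(f)}\mid\mathcal F_\infty]=e^{-N(f^\alpha)}\qquad\text{for all Borel }f\ge0.$$

*Proof.* Fix a ball $D$, a Borel set $A\subset D$ and $\eta>0$. Fix also a bounded $\mathcal F_{n_0}$-measurable variable $G\ge0$. For a bounded Borel function $u\ge0$ on $[0,\infty)$ with bounded support, set

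$$J(u)=\mathbb E\Big[G\int_Au(M\{x\})\,e^{-\eta M(D\setminus\{x\})}M(dx)\Big].$$

The inner integral is at most $CM(D)e^{-\eta M(D)}$, so it is bounded. We claim that

$$e^sJ(u(e^s\cdot))=e^{\alpha s}J(u)\qquad(s\in\mathbb R).\tag{9}$$

For $n\ge n_0$, let $\Delta=X_{2n}-X_n$, and write its covariance function as $n\rho_n$. Then $\rho_n(0)=1$, $|\rho_n|\le1$, and $\rho_n(y)=0$ for $|y|\ge Re^{-n}$. By (7), $M=e^{\sigma\Delta}\nu$, where $(\nu,G)$ is independent of $\Delta$.

For fixed $x$, tilting by

$$E_n(x)=\exp\Big(\frac{s\Delta(x)}{\sigma n}-\frac{s^2}{2\sigma^2n}\Big)$$

shifts $\sigma\Delta$ by $s\rho_n(\cdot-x)$. Condition on $(\nu,G)$, apply this at each $x$, and integrate against $\nu(dx)$. We obtain

$$\begin{aligned}&\mathbb E\Big[G\int_AE_n(x)\,u(M\{x\})\,e^{-\eta M(D\setminus\{x\})}M(dx)\Big]\\&\quad=e^s\,\mathbb E\Big[G\int_Au(e^sM\{x\})\exp\Big(-\eta\int_{D\setminus\{x\}}e^{s\rho_n(y-x)}M(dy)\Big)M(dx)\Big].\end{aligned}$$

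The right side tends to $e^sJ(u(e^s\cdot))$ by dominated convergence, since $e^{s\rho_n}\ge e^{-|s|}$. By Lemma 4, $E_n(x)\to e^{s\gamma/\sigma}=e^{\alpha s}$ for $M$-almost every $x$. Fatou's lemma gives "$\ge$" in (9). Replacing $(s,u)$ by $(-s,u(e^s\cdot))$ gives the reverse inequality.

By a monotone class argument, (9) holds for all bounded $\mathcal F_\infty$-measurable $G\ge0$. Monotone convergence then extends it to $\eta=0$.

Take $u=\mathbf 1_{\{0\}}$ and $G=e^{-M_c(A)}$. This shows that $M_c=0$ unless $\alpha=1$.

Next take $u(m)=\mathbf 1_B(m)/m$, where $B\subset(0,\infty)$ is a compact interval. This gives

$$\Lambda(A\times e^{-s}B)=e^{\alpha s}\Lambda(A\times B)\quad\text{almost surely}.$$

Use rational $s$ and countable generating families of sets $A$ and $B$. By (8), the measure $m^\alpha\Lambda(dx,dm)$ is locally finite, so it is almost surely invariant under all dilations of $m$. Hence

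$$\Lambda=N_0(dx)\,m^{-1-\alpha}dm$$

for a random Radon measure $N_0$.

If $\alpha=1$, then (8) forces $N_0=0$, so $M=M_c$.

If $\alpha<1$, the bound $\Lambda(\{x\}\times(0,\infty))\le1$ forces $N_0$ to be diffuse. The conditional law of $M$ then has no fixed atoms, so the atoms form a Poisson process of intensity $\Lambda$. The claim follows with $N=\alpha^{-1}\Gamma(1-\alpha)N_0$. ∎

Suppose that $\alpha<1$ and that two random measures satisfy

$$\mathbb Ee^{-M(f)}=\mathbb Ee^{-N(f^\alpha)}\qquad\text{for all Borel }f\ge0.\tag{10}$$

Stationarity, range and nontriviality can be read from the Laplace functional, so $M$ and $N$ share them. Now apply (10) to the random function $(fe^{\omega_t})(e^{-t}\cdot)$. It shows that $M$ satisfies (⋆) with $\omega_t$ if and only if $N$ satisfies (⋆) with $\alpha\omega_t$.

Every solution $M$ has such an $N$, by Proposition 5. Every $N$ has such an $M$, by the Poisson construction. **Thus (c), including existence, follows from (b).**

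## 4. Uniqueness when α = 1

Now $\sigma=\gamma$, and $M$ is a diffuse measure determined by the fields $\zeta_i^j$. Put

$$W_n(dx)=e^{\gamma X_n(x)-\gamma^2n/2}dx.$$

For a cube $I$ of generation $n$, the mass $W_n(I)$ is the average of $e^{\omega_n}$ over $I$.

### Pairs of cubes

Let $L=R+\sqrt d$. Let $\mathcal D_n$ be the set of ordered pairs $(I,J)$ of cubes of generation $n$ that meet $Q$ and satisfy

$$Le^{-n}\le\operatorname{dist}(I,J)\le9Le^{-n}.$$

Then $|\mathcal D_n|\le Ce^{dn}$. For such a pair, $M(I)$ and $M(J)$ are independent given $\mathcal F_n$. By (5) and (7), for $0<\theta<1$,

$$\mathbb E\big[(M(I)\wedge1)(M(J)\wedge1)\mid\mathcal F_n\big]\le C\big(W_n(I)W_n(J)\big)^\theta.\tag{11}$$

The total exponent $2\theta$ can exceed $1$. The next lemma turns this gain into a first moment bound.

**Lemma 6.** Every finite diffuse measure $\mu$ on $Q$ satisfies

$$\mu(Q)\le1+\sum_{n\ge1}\sum_{(I,J)\in\mathcal D_n}(\mu(I)\wedge1)(\mu(J)\wedge1).$$

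*Proof.* Assume $\mu(Q)>1$. For $x\in Q$, let $r(x)=\sup\{r:\mu(B(x,r))\le1\}$. The open ball of radius $r(x)$ around $x$ has mass at most $1$. The closed ball has mass at least $1$.

Let $y\in Q$ with $0<|y-x|\le r(x)$. Choose $n\ge1$ such that $3Le^{-n}\le|y-x|<3eLe^{-n}$. The cubes $I\ni x$ and $J\ni y$ of generation $n$ form a pair in $\mathcal D_n$. Also $I\subset B(x,r(x))$, so $\mu(I)\le1$.

These cubes $J$ cover a set of mass at least $1$. Therefore

$$\sum_n\sum_{(I,J)\in\mathcal D_n}\mathbf 1\{x\in I,\ \mu(I)\le1\}\,(\mu(J)\wedge1)\ge1 .$$

Integrate against $\mu(dx)$. ∎

### The subcritical case

Let $\gamma^2<2d$. Choose $p=2\theta\in(1,2)$ with $\psi(p)=(p-1)(\gamma^2p/2-d)<0$. By the Cauchy–Schwarz and Jensen inequalities,

$$\mathbb E\big(W_n(I)W_n(J)\big)^\theta\le\mathbb Ee^{p\omega_n(0)}=e^{(\psi(p)-d)n}.$$

Lemma 6 and (11) give $c:=\mathbb EM(Q)<\infty$. By (7) and stationarity, $\mathbb E[M(A)\mid\mathcal F_n]=cW_n(A)$ for bounded $A$. Since $M$ is $\mathcal F_\infty$-measurable, $M=c\lim_nW_n$.

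### The critical case: estimates

For the rest of this section, $\gamma^2=2d$. For $a\ge0$, define

$$S_n(x)=\gamma Y_n(x)-d(V_n+n),\qquad S_n^*(x)=\max_{0\le i\le n}S_i(x),$$

$$A_a=\{x:\ S_n(x)\le a\text{ for all }n\}.$$

To control oscillations, put

$$\Gamma_i(x)=e^{-i}\sup_{|y-x|\le11Le^{-i}}|\nabla(Y_i-Y_{i-1})(y)|,\qquad O_n(x)=11L\gamma\sum_{i=1}^ne^{i-n}\Gamma_i(x).$$

Then

$$|S_i(y)-S_i(x)|\le O_n(x)\qquad\text{for }i\le n,\ |y-x|\le11Le^{-n}.\tag{12}$$

We omit the argument when $x=0$. Let $\widetilde{\mathbb P}$ be the law of the fields that has density $e^{S_n+dn}=e^{\gamma Y_n-\gamma^2V_n/2}$ on each $\mathcal G_n$. Put $\chi_i=S_i-S_{i-1}$. Under $\widetilde{\mathbb P}$, the pairs $(\chi_i,\Gamma_i)$ are independent, and $\chi_i$ is Gaussian with mean $-d(1-v_i)$ and variance $2dv_i$. Moreover,

$$\sup_i\widetilde{\mathbb E}e^{K\Gamma_i}<\infty\qquad\text{for every }K.\tag{13}$$

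Indeed, the spectral measure of $(Y_i-Y_{i-1})(e^{-i}\cdot)$ has mass at most $1$ and lies in the unit ball. So all partial derivatives of this field have variance at most $1$. The tilt adds a deterministic function with gradient at most $\gamma$. Sobolev embedding and Gaussian concentration give (13).

**Lemma 7.** Let $P_n=2S_n^*-S_n\ge0$. For all $\varepsilon,K>0$,

$$\sum_n\widetilde{\mathbb E}\,e^{-\varepsilon P_n+KO_n}<\infty .$$

*Proof.* We may decrease $\varepsilon$, so assume that $\widetilde{\mathbb E}e^{\varepsilon|\chi_i|}\le2$ for all $i$.

For $a\ge0$, let $\tau=\inf\{n:S_n>a\}$. The Gaussian hazard rate is increasing and $\chi_i$ has nonpositive mean. So for $u\ge0$, the law of $\chi_i-u$ given $\chi_i>u$ is dominated by that of $\sqrt{2d}\,|Z|$, with $Z$ standard normal. Hence $\widetilde{\mathbb E}e^{\varepsilon S_{n\wedge\tau}}\le Ce^{\varepsilon a}$, uniformly in $n$ and $a$. On the other hand,

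$$\widetilde{\mathbb E}e^{\varepsilon S_{(n+1)\wedge\tau}}-\widetilde{\mathbb E}e^{\varepsilon S_{n\wedge\tau}}=\big(\widetilde{\mathbb E}e^{\varepsilon\chi_{n+1}}-1\big)\,\widetilde{\mathbb E}[e^{\varepsilon S_n};\tau>n],$$

and $\widetilde{\mathbb E}e^{\varepsilon\chi_n}\to e^{d\varepsilon^2}>1$. Sum this identity over large $n$, and use $S_n\le a$ for the finitely many remaining terms. We get

$$\sum_n\widetilde{\mathbb E}[e^{\varepsilon(S_n-a)};S_n^*\le a]\le C,$$

with $C$ independent of $a$. On $\{a-1\le S_n^*\le a\}$ we have $e^{-\varepsilon P_n}\le e^{2\varepsilon-\varepsilon a}e^{\varepsilon(S_n-a)}$. Summing over $a=1,2,\dots$ gives $\sum_n\widetilde{\mathbb E}e^{-\varepsilon P_n}<\infty$.

By convexity, for a suitable $K'$,

$$e^{KO_n}\le1+\sum_{m=0}^{n-1}e^{-m}e^{K'\Gamma_{n-m}}.$$

Also $P_n\ge P_{n-m-1}-\sum_{i=n-m}^n|\chi_i|$. Independence, (13) and the Cauchy–Schwarz inequality at index $n-m$ give

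$$\widetilde{\mathbb E}e^{-\varepsilon P_n+K'\Gamma_{n-m}}\le C\,2^m\,\widetilde{\mathbb E}e^{-\varepsilon P_{n-m-1}}.$$

Since $2<e$, the resulting double series converges. ∎

**Lemma 8.** Almost surely, $\bigcup_aA_a=\mathbb R^d$. For every $a\ge0$, we have $\mathbb EM(Q\cap A_a)<\infty$.

*Proof.* Choose a point $x_I\in I\cap Q$ in each cube $I$ meeting $Q$.

Suppose that $Q\not\subset A_a$. Let $n$ be the first index with $\sup_QS_n>a$. By (12), some cube $I$ of generation $n$ satisfies

$$S_{n-1}^*(x_I)\le a<S_n(x_I)+O_n(x_I).$$

A union bound and stationarity give

$$\mathbb P(Q\not\subset A_a)\le C\sum_{n\ge1}\widetilde{\mathbb E}\big[e^{-S_n};\ S_{n-1}^*\le a<S_n+O_n\big].$$

On this event, $-S_n\le O_n-a$ and $P_n\le S_n+2O_n$. Therefore $-S_n\le(3O_n-a-P_n)/2$. By Lemma 7, the probability is at most $Ce^{-a/2}$. With stationarity, this proves the first assertion.

For the second, let $I$ be a cube of generation $n$ and put

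$$U_I=e^{dn}\int_Ie^{\gamma(X_n-Y_n)(x)-d(n-V_n)}dx .$$

This variable is independent of $\mathcal G_n$. We first show that $\mathbb EU_I^2\le C$, uniformly in $n$. The covariance of $X_n-Y_n$ at lag $e^{-n}z$ is

$$C_n(z)=\int\kappa(d\xi)\int_0^n\mathbf 1\{e^{-u}|\xi|>e^{-1}\}\cos(e^{-u}\xi\cdot z)\,du .$$

Write $\hat\xi=\xi/|\xi|$. The inner integral equals $\int\cos(r\hat\xi\cdot z)\,dr/r$ over a subinterval of $[e^{-1},|\xi|]$. It is at most $\log_+(e|\xi|)$, and also at most $C+\log_+(1/|\hat\xi\cdot z|)$.

Choose $K$ with $\gamma^2\kappa(|\xi|>K)\le\frac12$. Use the first bound for $|\xi|\le K$ and the second for $|\xi|>K$. Jensen's inequality gives

$$e^{\gamma^2C_n(z)}\le C\Big(1+\int_{|\xi|>K}|\hat\xi\cdot z|^{-1/2}\kappa(d\xi)\Big).$$

Thus $\mathbb EU_I^2=\iint_{Q^2}e^{\gamma^2C_n(z-z')}dz\,dz'\le C$.

Let $\mu$ be the restriction of $M$ to $Q\cap A_a$, and let $(I,J)\in\mathcal D_n$. By (12), $\mu(I)>0$ implies the $\mathcal G_n$-measurable event $S_n^*(x_I)\le a+O_n(x_I)$. Again by (12),

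$$W_n(I)W_n(J)\le e^{2(S_n(x_I)+O_n(x_I))}\,U_IU_J.$$

Apply (11) with $\theta=3/4$, and then use $S_n/2=S_n^*-P_n/2$:

$$\begin{aligned}\mathbb E[(\mu(I)\wedge1)(\mu(J)\wedge1)]&\le Ce^{-dn}\,\widetilde{\mathbb E}\big[e^{S_n/2+3O_n/2};\ S_n^*\le a+O_n\big]\\&\le Ce^{a-dn}\,\widetilde{\mathbb E}e^{-P_n/2+5O_n/2}.\end{aligned}$$

Lemmas 6 and 7 give $\mathbb E\mu(Q)<\infty$. ∎

### The critical case: identification

**Lemma 9.** Let $(\beta_i)$ be any real sequence. There is at most one probability law $\mathbf Q$ on sequences $(y_i)_{i\ge1}$ with the following two properties.

1. For each $n$, the law of $(y_1,\dots,y_n)$ has a density of the form $H_n(y_n)\prod_{i\le n}\mathbf 1\{y_i\le\beta_i\}$ with respect to the law of $(Y_1(0),\dots,Y_n(0))$.
2. Almost surely, $y_n/V_n\to\gamma$.

*Proof.* Let $\mathbf B_{n,z}^\beta$ be the law of $(Y_i(0))_{i<n}$ conditioned on $Y_n(0)=z$ and on $Y_i(0)\le\beta_i$ for all $i<n$. By property 1, this is the conditional law of $(y_i)_{i<n}$ under $\mathbf Q$, given $y_n=z$.

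Its Lebesgue density is proportional to

$$\prod_{i\le n}e^{-(y_i-y_{i-1})^2/(2v_i)}\prod_{i<n}\mathbf 1\{y_i\le\beta_i\},\qquad y_0=0,\quad y_n=z .$$

The function $(s,t)\mapsto(s-t)^2$ is submodular. So Preston's inequality shows that $\mathbf B_{n,z}^\beta$ is stochastically increasing in $z$ and in $\beta$.

Let $z\le z'$ and $\delta=(z'-z)/V_n$. Subtracting $\delta V_i$ from $y_i$ maps $\mathbf B_{n,z'}^\beta$ to $\mathbf B_{n,z}^{\beta-\delta V}$, which is dominated by $\mathbf B_{n,z}^\beta$.

Let $\Phi(y_1,\dots,y_l)$ be bounded, increasing and 1-Lipschitz for the supremum norm. For $n>l$, these comparisons give

$$0\le\mathbf B_{n,z'}^\beta\Phi-\mathbf B_{n,z}^\beta\Phi\le V_l\,\frac{z'-z}{V_n}.$$

By property 2 and bounded convergence, $\mathbf Q\Phi=\lim_n\mathbf B_{n,\gamma V_n}^\beta\Phi$. The right side does not depend on $\mathbf Q$, and such functions $\Phi$ determine the law. ∎

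Put $c_a=\mathbb EM(Q\cap A_a)$. By Lemma 8, $c_a\in(0,\infty)$ for large $a$. With $\beta_i=(a+d(V_i+i))/\gamma$, we have

$$A_a=\{x:Y_i(x)\le\beta_i\text{ for all }i\ge1\}.$$

Write $M=e^{\gamma Y_n}\widehat M_n$, where $\widehat M_n=e^{\gamma(X_n-Y_n)-2dn}M^{(n)}$. The measure $\widehat M_n$ and the field $Z=(Y_l-Y_n)_{l>n}$ are jointly stationary, and together they are independent of $\mathcal G_n$. For measurable $\Psi\ge0$,

$$\mathbb E\int\Psi(x,Z(x))\,\widehat M_n(dx)=\int dw\ \mathbb E\int_Q\Psi(w,Z(x))\,\widehat M_n(dx).$$

To see this, insert $1=\int\mathbf 1_Q(x-w)\,dw$ and use stationarity and Tonelli's theorem. No integrability is needed.

Consequently, for bounded Borel $D$ and measurable $\Phi\ge0$,

$$\mathbb E\Big[\int_{D\cap A_a}\Phi(Y_1(x),\dots,Y_n(x))\,M(dx)\ \Big|\ \mathcal G_n\Big]=c_a\int_D(\Phi g_n)(Y_1(x),\dots,Y_n(x))\,dx,\tag{14}$$

where $g_n(y_1,\dots,y_n)=H_n(y_n)\prod_{i\le n}\mathbf 1\{y_i\le\beta_i\}$ and

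$$H_n(y)=c_a^{-1}e^{\gamma y}\,\mathbb E\,\widehat M_n\{x\in Q:\ y+Y_l(x)-Y_n(x)\le\beta_l\text{ for all }l>n\}.$$

Define a probability law on sequences by

$$\mathbf Q_a(\cdot)=c_a^{-1}\,\mathbb E\,M\{x\in Q\cap A_a:\ (Y_i(x))_{i\ge1}\in\cdot\}.$$

By (14), it has property 1 of Lemma 9, with densities $g_n$. By Lemma 4, it has property 2. Hence **the functions $g_n$ do not depend on the solution $M$**, up to Lebesgue-null sets.

Let $M'$ be a second solution, with constants $c_a'$. By Proposition 5, we may realize $M$ and $M'$ as functions of the same fields $\zeta_i^j$. Take $\Phi=1$ in (14) and let $n\to\infty$. Since $\mathcal G_\infty=\mathcal F_\infty$, martingale convergence gives

$$M(D\cap A_a)/c_a=M'(D\cap A_a)/c_a'\qquad\text{almost surely}.$$

Let $a\to\infty$ through the integers, and use Lemma 8. For $D=Q$, the deterministic ratios $c_a/c_a'$ converge to $M(Q)/M'(Q)\in(0,\infty)$. This limit is therefore a constant $c$. General $D$ then gives $M=cM'$. This proves uniqueness in the critical case.

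## 5. Existence and end of the proof

Fix a seed $k$ vanishing outside $B(0,R)$, and let $\alpha=1$. For $t>0$ and $f\in C_c^+$, the bounded function

$$(\gamma,\nu)\longmapsto\mathbb E\exp\Big(-\int f(x)\,e^{\gamma X_t(x)-(d+\gamma^2/2)t}\,\nu(e^tdx)\Big)\tag{15}$$

is jointly continuous, with the vague topology on $\nu$. Indeed, the integrand is continuous in $(\gamma,x)$ with values in $L^1(\mathbb P)$. A partition of unity in $x$ approximates it uniformly by finite sums, for which continuity is clear.

**Subcritical case.** This is classical [1, 10]. We recall the argument to cover all seeds. The martingale $W_t=e^{\gamma X_t-\gamma^2t/2}dx$ converges vaguely to a stationary measure of range $R$.

Choose $p\in(1,2)$ with $\psi(p)<0$. Consider the variables $(W_{n+1}-W_n)(I\cap Q)$, for $I$ of generation $n$. Given the field up to time $n$, they are centred and split into boundedly many independent families. The von Bahr–Esseen inequality gives

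$$\mathbb E|W_{n+1}(Q)-W_n(Q)|^p\le Ce^{dn}\,\mathbb Ee^{p\omega_{n+1}(0)}\le Ce^{\psi(p)n}.$$

So the limit is nonzero. Finally, $W_{t+s}\overset{\rm law}{=}e^{\omega_t}\widetilde W_s(e^t\cdot)$. Letting $s\to\infty$ and using the continuity of (15) proves (⋆).

**Critical case.** Let $\gamma_n\uparrow\sqrt{2d}$, and normalize $N_n=N_{k,\gamma_n}$ by $\mathbb Ee^{-N_n(Q)}=1/2$.

Consider a subsequential limit in law of $N_n(Q)$ on $[0,\infty]$. Its mass $p$ at infinity is at most $1/2$. Inequality (2), with $\ell=1$, passes to the limit. Letting $\lambda\downarrow0$ in it gives

$$p\ge1-(1-p)^{2^d}.$$

Hence $p=0$. By stationarity, $(N_n)$ is tight for the vague topology.

Any subsequential limit $N$ is stationary and has range $R+1$. It satisfies (⋆), by the continuity of (15). A stationary random measure does not charge $\partial Q$, so $\mathbb Ee^{-N(Q)}=1/2$. Thus $N$ is a solution. By Section 4, all subsequential limits have the same law, so the whole family converges.

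If $k$ is $C^1$, then [7, Theorem 4] states that the derivative martingale converges almost surely to a positive measure with full support, which satisfies (⋆) with $\alpha=1$ and $\gamma=\sqrt{2d}$. This measure is stationary and has finite range by construction. By uniqueness, it has the law of a constant multiple of $N$.

This proves (b). Part (c) follows from the reduction at the end of Section 3. Part (a) follows from Proposition 3 and these constructions. ∎

## 6. The hypotheses are needed

*Stationarity.* The restriction of a solution to the half-space $\{x_1>0\}$ still satisfies (⋆) and has finite range.

*Short range.* For $d\ge2$, this cannot be replaced by ergodicity. Let $(H_i,z_i)$ be a Poisson process with intensity $dH\,z^{-3/2}dz$, where $dH$ is the motion-invariant measure on affine hyperplanes. Let $\nu$ be the sum of the surface measures of the $H_i$, with weights $z_i$.

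Then $\nu$ is locally finite, stationary, ergodic and diffuse. It satisfies $\nu(e^t\cdot)\overset{\rm law}{=}e^{(d+1)t}\nu$, which is (⋆) with $\omega_t=-(d+1)t$. For this $\omega_t$ we have $\alpha=d/(d+1)<1$, so every short-range solution is purely atomic.

The same equation arises for discrete cascades [14]. The Theorem shows that, under the two hypotheses above, the continuum has no solutions beyond those predicted by the discrete theory.
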